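# The Sine-Gordon Equation in the Semiclassical Limit: The Two-Phase Region Generated by a Separatrix Crossing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the semiclassical limit of the sine-Gordon Cauchy problem in a fixed neighborhood of any point where real-analytic initial data cross the pendulum separatrix transversally. The data are not replaced by a soliton approximation. Throughout the neighborhood the solution is locally within $O(\epsilon)$ of a finite-gap solution of genus at most two, whose spectral curve has a limit. The genus is two exactly between two caustics, which leave the crossing faster than light, like $(t/\log(1/t))^{2/3}$. Between them we obtain pointwise asymptotics, including both phases. As $t\downarrow0$, the rescaled curve tends to a quartic of the family that governs rational Painlevé-II functions of large degree.

## 1. Introduction

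We consider the Cauchy problem
$$\epsilon^2u_{tt}-\epsilon^2u_{xx}+\sin u=0,\qquad u(x,0)=F(x),\qquad \epsilon u_t(x,0)=G(x) \tag{1.1}$$
as $\epsilon\downarrow0$ with $F$ and $G$ fixed. At first each point $x$ carries an independent pendulum of energy
$$H(x)=\tfrac12G(x)^2+1-\cos F(x),$$
which rotates if $H>2$ and librates if $H<2$. One-phase modulation theory breaks down where $H$ passes through $2$. Plots of exact solutions show a region of more complicated oscillations growing out of such a point [3, 4].

The known results concern *fluxon condensates*. These are reflectionless solutions that approximate even, bell-shaped data with $F=0$ along a sequence of values of $\epsilon$. Buckingham and Miller proved one-phase asymptotics for them at small times away from the crossing [4]. In a window of size $\epsilon^{2/3}\times\epsilon\log(1/\epsilon)$ around the crossing, they found a grid of kinks positioned by rational Painlevé-II functions [3]. This window shrinks to a point with $\epsilon$. At fixed positive times they expected theta functions of higher genus. Reaching that regime is stated as an open problem in [5], where it motivates the large-degree analysis of the rational functions (see also [2]). Lu and Miller [14] treat a gradient catastrophe for condensates with no crossing.

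Since the waves are unstable, an $O(\epsilon)$ change of data cannot be neglected at a fixed time. Results on condensates therefore apply to (1.1) itself only for special data, such as multiples of $\operatorname{sech}x$.

Here we describe the fixed-time regime for (1.1) itself, at every transversal crossing of analytic data. We use no scattering data. We show that the solution obeys a *string equation* up to exponentially small errors, and that this equation forces the genus to be at most two. The limiting curve is then identified through a harmonic map into a tripod.

Several tools are borrowed:

- The exponentially accurate iteration of §2 comes from adiabatic theory [16, 17].
- Transport along characteristics goes back to Krichever [13].
- Approximate string equations appear in [8, 15], and WKB analysis in the spectral variable is the isomonodromy method [12].
- Harmonic maps into trees are studied in [11], and the related Boutroux conditions in [1, 5].
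- The phases are computed by the steepest descent method of [6, 7].

### 1.1. Notation and terminology

We write $\sigma_1,\sigma_2,\sigma_3$ for the Pauli matrices, $*$ for complex conjugation, $\dagger$ for the adjoint, and $J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$. Points of spacetime are $P=(x,t)$, and $\mathscr D=\{|x|+|t|\le\delta\}$.

The spectral parameter is $\lambda=ie^z$, so the upper half-plane is the strip $\mathscr S=\{|\operatorname{Im}z|<\pi/2\}$. We denote by $\mathscr O_s$ the $\lambda$-sphere with the disc $|z|<s$ and its image under $\lambda\mapsto-\lambda$ removed.

The relation $X\approx Y$ means $X-Y=O(e^{-c/\epsilon})$ for some $c>0$. Small constants $r,\delta_*,\delta$ are chosen in this order, and then $\epsilon$ is taken small. Constants $C$ do not depend on $\delta$ or $\epsilon$.

### 1.2. Assumptions and definitions

**Assumption 1.1.** The functions $F$ and $G$ are real-analytic near $x=0$, with $H(0)=2$ and $a:=-H'(0)>0$.

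Translation and reflection bring any transversal crossing to this form. By finite propagation speed, nothing is required of the data elsewhere.

The equation in (1.1) is the compatibility condition of $\epsilon\Phi_x=U\Phi$ and $\epsilon\Phi_t=V\Phi$, where
$$4iU=\lambda n_+-\lambda^{-1}n_-+\epsilon u_t\sigma_3,\qquad 4iV=\lambda n_++\lambda^{-1}n_-+\epsilon u_x\sigma_3,\qquad n_\pm=e^{\pm iu\sigma_3/2}\sigma_1. \tag{1.2}$$

**Definition 1.1 (Finite-gap solutions).** A solution $\dot u(X,T)$ of the equation with $\epsilon=1$ has *genus at most two* if, for some constant $b>0$ and some off-diagonal Hermitian matrix $L_0(X,T)$, the matrix
$$L=\lambda^2n_++\lambda(\dot u_T+\dot u_X)\sigma_3+L_0+b\lambda^{-1}(\dot u_T-\dot u_X)\sigma_3-b\lambda^{-2}n_- \tag{1.3}$$
satisfies $L_X=[U,L]$ and $L_T=[V,L]$. Then $L^2=\lambda^{-4}R(\lambda^2)I$ for a monic quartic $R$ independent of $(X,T)$, the *spectral polynomial*.

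If $R$ has simple roots, the curve $\nu^2=wR(w)$ has genus two and $\dot u$ is a two-phase wave, given by its theta functions [9].

At $t=0$ the matrix $U$ does not depend on $\epsilon$. Its eigenvalues are $\pm p$, where
$$p(x,z)^2=\tfrac14\sinh^2z+\tfrac18(2-H(x)),\qquad p(0,z)=\tfrac12\sinh z .$$
For small $z$ there is one turning point $x_*(z)$ near $0$. If $\chi$ is the local inverse of $x\mapsto1-H(x)/2$, then
$$\Theta(z):=\int_{x_*(z)}^0p\,dx=\sinh^3z\int_0^1s^2\chi'\big((s^2-1)\sinh^2z\big)\,ds=\kappa z^3+O(z^5),\qquad\kappa=\frac2{3a}.$$

The *tripod* $\mathbb T\subset\mathbb R^3$ consists of the permutations of $(-\rho,\rho,\rho)$ with $\rho\ge0$. Indices of triples are read modulo $3$.

**Problem 1.1 (Scalar problem).** Given $P=(x,t)$, put $f_0=\frac12\operatorname{Re}(x\sinh z+t\cosh z)$. Find real functions $f,h_0,h_1,h_2$ with the following properties.

- **Exterior condition:** $f$ is harmonic in $\mathscr S\cap\{|z|>r\}$ and vanishes on $\partial\mathscr S$, and $f-f_0$ is bounded.
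- **Interior condition:** For $|z|<2r$, each $h_j$ is continuous and subharmonic, and $(h_0,h_1,h_2)\in\mathbb T$.
- **Matching:** For $k\in\mathbb Z$, $r<|z|<2r$ and $|\arg z-k\pi/3|\le\pi/3$,
$$h_k=(-1)^{k+1}(f+\operatorname{Re}\Theta). \tag{1.4}$$

### 1.3. Statement of results

Under Assumption 1.1, the following hold for sufficiently small $r$ and $\delta$ independent of $\epsilon$.

**Theorem 1.1 (Uniform finite-gap approximation).** *For each $P\in\mathscr D$ and small $\epsilon$ there is a solution $\dot u$ of genus at most two such that*
$$u(x+\epsilon X,t+\epsilon T)=\dot u(X,T)+O(\epsilon).$$
*The same estimate holds for first derivatives in $(X,T)$. It is uniform for $P\in\mathscr D$ and bounded $(X,T)$.*

**Theorem 1.2 (The limiting spectral curve).** *For $P\in\mathscr D$, Problem 1.1 has a unique solution. Put $\beta=2\partial_zf$ and $\gamma=\Theta'+\beta$. Then $q=\gamma^2$ extends holomorphically to $|z|<2r$ and has four zeros $z_1,\dots,z_4$ there. The spectral polynomial of $\dot u$ converges, uniformly on $\mathscr D$, to*
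$$R(w)=\prod_{j=1}^4(w+e^{2z_j}).$$
*Moreover, let $b_+$ be the coefficient of $\lambda^{-1}$ in $4i\beta$ at $\lambda=\infty$, and $b_-$ the coefficient of $\lambda$ at $\lambda=0$. Then, weak-$*$ in $L^\infty(\mathscr D)$,*
$$\cos u\rightharpoonup\tfrac12(\partial_x-\partial_t)b_+,\qquad \epsilon^2(u_t\pm u_x)^2\rightharpoonup\mp(\partial_x\pm\partial_t)b_\pm .$$

The function $I(\theta)=\frac23\coth\theta-\frac16\sinh2\theta-\theta$ decreases on $(0,\infty)$ and has one zero $\theta_+$. Put $s_+=(\frac1{12}\sinh^2\theta_+)^{1/3}$ and
$$y_-=-\frac9{12^{2/3}}=-1.717\ldots,\qquad y_+=\frac1{2s_+}-3s_+^2=0.909\ldots,\qquad \sigma(t)=\Big(\frac{12}a\Big)^{1/3}\Big(\frac t{\log(1/t)}\Big)^{2/3}.$$
A *local limit at $P$* is a subsequential limit of $u(P_n+\epsilon_n(X,T))$ modulo $4\pi$, where $\epsilon_n\to0$ and $P_n\to P$.

**Theorem 1.3 (The two-phase region).** *There are $\delta_1,t_1>0$ and continuous functions $x_-<x_+$ on $(0,t_1]$, with*
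$$x_\pm(t)\sim y_\pm\,\sigma(t),\qquad t\downarrow0,$$
*such that the following holds for $|x|\le\delta_1$ and $0<t\le t_1$.*

1. *If $x<x_-(t)$, every local limit is a superluminal rotational traveling wave.*
2. *If $x_-(t)<x<x_+(t)$, the roots of $R$ are simple, so every local limit has genus exactly two.*
3. *If $x>x_+(t)$, every local limit is a superluminal librational traveling wave.*

**Theorem 1.4 (Pointwise two-phase asymptotics).** *Between the caustics $q$ has exactly two real zeros $z_1<z_2$. Put*
$$\vartheta_1(P)=\frac1{2i}\oint_{|z|=3r/2}\gamma\,dz,\qquad\vartheta_2(P)=\int_{z_1}^{z_2}|q|^{1/2}dz .$$
*Then, uniformly on compact subsets of this region,*
$$e^{-iu(P)/2}=e^{-iF(0)/2}\,\dot M_{11}\big|_{\lambda=0}+O(\epsilon).$$
*Here $\dot M$ solves Riemann-Hilbert Problem 6.1, which depends on $\epsilon$ only through the angles $\vartheta_1/\epsilon$ and $\vartheta_2/\epsilon$ modulo $2\pi$.*

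Since $\sigma(t)\gg t$, the caustics lie far outside the light cone of the crossing. Two-phase waves thus appear at points whose domain of dependence never meets the separatrix. The information reaches them through the analytic continuation of the data.

The link with [3, 5] is made in §5. As $t\downarrow0$ with $x/\sigma(t)\to y$, the rescaled $q$ tends to $9\zeta^4+6y\zeta^2+6\zeta+\text{const}$. Up to scaling this is the quartic of [5] at the point $4^{1/3}y$. Also $\vartheta_1/\pi\sim3t/(2\log(1/t))$. Setting $\vartheta_1=\pi m\epsilon$ returns, to leading order, the time $\frac23m\epsilon\log(1/\epsilon)$ of the $m$th kink in [3].

Theorem 1.1 holds across the caustics and in the window of [3], but Theorem 1.4 is not claimed to be uniform there. We do not treat tangential contact or large times.

## 2. The Lax Equation on the Initial Line

In this section $t=0$ and $x$ is complex. All estimates hold on slightly larger domains than stated, so they may be differentiated.

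We use the classical WKB theorem [10] in the following form. Let $B(s)$ be holomorphic, bounded and traceless on a simply connected domain, with eigenvalues $\pm b(s)$ bounded away from zero. Let $\epsilon\psi'=B\psi$, with $\psi(s_0)$ an eigenvector for $b(s_0)$. Then
$$\psi(s)=e^{\epsilon^{-1}\int_{s_0}^sb}\,\big(e(s)+O(\epsilon)\big)$$
along paths of bounded length, in a compact subset of the domain, on which $\operatorname{Re}\int b$ does not decrease. Here $e$ is a nonvanishing eigenvector determined by $B$ and $\psi(s_0)$. The error depends only on the stated bounds.

### 2.1. Three subdominant solutions

Let $\Sigma_k=\{r/4\le|z|\le4r,\ |\arg z-(2k-1)\pi/6|\le\pi/4\}$. These sectors cover an annulus.

**Proposition 2.1.** *There are solutions $\psi_0,\psi_1,\psi_2$ of $\epsilon\psi_x=U\psi$, holomorphic for $|x|\le2\delta_*$ and $|z|\le4r$, with*
$$\det(\psi_j,\psi_{j+1})=1,\qquad\psi_0+\psi_1+\psi_2=0. \tag{2.1}$$
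*For $z\in\Sigma_k$, the matrix $\Psi_k=(\psi_{k-1},\psi_k)$ satisfies*
$$\Psi_k(0,z)=(E_k(z)+O(\epsilon))e^{(-1)^k\Theta(z)\sigma_3/\epsilon},\qquad(-1)^k\Psi_k\sigma_3\Psi_k^{-1}=U/p+O(\epsilon). \tag{2.2}$$
*The $E_k$ are holomorphic and independent of $\epsilon$, and $E_{k+1}=E_kJ$ on overlaps.*

*Proof.* The equation $\frac23\xi^{3/2}=\int_{x_*}^xp\,dx$ defines a local coordinate $\xi(x,z)$, with $\xi(0,z)$ a positive multiple of $z^2(1+O(z^2))$. Let $S_j$ be the branch of $\frac23\xi^{3/2}$ that is positive on $\arg\xi=2\pi j/3$ and is cut along the opposite ray.

Fix a small $\varrho>0$ before choosing $r$. Prescribe $\psi_j$ at $\xi=2\varrho e^{2\pi ij/3}$ as $e^{-S_j/\epsilon}$ times an eigenvector of $U$ for $-\partial_xS_j$, holomorphic in $z$. Each point of the slit disc $0<|\xi|\le\varrho$ can be reached by horizontal and vertical segments of the $S_j$-plane on which $\operatorname{Re}S_j$ does not increase. Hence $\psi_j=e^{-S_j/\epsilon}(e_j+O(\epsilon))$ on compact subsets of the slit disc.

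Between the $j$th and $(j+1)$st rays we have $S_j+S_{j+1}=0$. So $\det(\psi_j,\psi_{j+1})=w_j(z)+O(\epsilon)$, with $w_j\ne0$ on $|z|\le4r$. Three holomorphic scalar factors make these determinants equal to $1$, and this implies the linear relation in (2.1).

If $\delta_*\ll r^2$ and $z\in\Sigma_k$, then $\xi$ stays away from the cuts of $S_{k-1}$ and $S_k$, and $S_k(0,z)=(-1)^k\Theta(z)$. This gives (2.2). The last assertion follows from
$$\Psi_{k+1}=\Psi_k\begin{pmatrix}1&0\\1&1\end{pmatrix}J, \tag{2.3}$$
since $(-1)^k\operatorname{Re}\Theta>0$ on $\Sigma_k\cap\Sigma_{k+1}$. ∎

### 2.2. An almost invariant involution

For $|x|\le2\delta_*$, both $U/p$ and $1/p$ are holomorphic on $\mathscr O_{r/4}$, including $\lambda=0$ and $\lambda=\infty$.

**Proposition 2.2.** *There is a traceless involution $\Pi^0=U/p+O(\epsilon)$, holomorphic on $\{|x|\le\delta_*\}\times\mathscr O_{r/4}$, with the following properties.*

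*(a) With $p_\epsilon=\frac12\operatorname{tr}(U\Pi^0)$, we have $U\approx p_\epsilon\Pi^0+\frac\epsilon2\Pi^0_x\Pi^0$ for $\frac14\le|\lambda|\le4$.*

*(b) For $z\in\Sigma_k$ we have $\Pi^0\approx(-1)^k\Psi_k\sigma_3\Psi_k^{-1}$.*

*(c) For real $x$, the matrix $\Pi=\Pi^0$ satisfies*
$$\Pi(\lambda^*)=\Pi(\lambda)^\dagger,\qquad\Pi(-\lambda)=-\sigma_3\Pi(\lambda)\sigma_3, \tag{2.4}$$
*and, at $\infty$ and $0$ respectively,*
$$\Pi=n_++\lambda^{-1}\epsilon(u_t+u_x)\sigma_3+O(\lambda^{-2}),\qquad\Pi=-n_-+\lambda\epsilon(u_t-u_x)\sigma_3+O(\lambda^2). \tag{2.5}$$

*Proof.* Put $\mathcal N(Y)=Y/\sqrt{-\det Y}$ and
$$\mathcal T\Pi=\mathcal N\Big(\frac Up-\frac\epsilon{2p}\Pi_x\Pi\Big),\qquad\Pi_0=\frac Up,\qquad\Pi_{n+1}=\mathcal T\Pi_n .$$
For involutions near $U/p$ with bounded derivatives,
$$\|\mathcal T\Pi-\mathcal T\Pi'\|\le C\epsilon\big(\|\Pi_x-\Pi_x'\|+\|\Pi-\Pi'\|\big).$$
By Cauchy's estimate, $\mathcal T$ halves distances if the $x$-disc shrinks by $\Lambda\epsilon$, with $\Lambda$ large and fixed. Inductively, $\|\Pi_{n+1}-\Pi_n\|\le C\epsilon2^{-n}$ on $|x|\le2\delta_*-n\Lambda\epsilon$. The derivatives of these differences are $O(2^{-n})$ on the next disc, so $\partial_x\Pi_n$ stays bounded.

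Let $\Pi^0=\Pi_n$ with $n=\lfloor\delta_*/(2\Lambda\epsilon)\rfloor$. Then $\mathcal T\Pi^0\approx\Pi^0$, which is (a).

An involution near $U/p$ that solves $\epsilon\Pi_x=[U,\Pi]$ is a fixed point of $\mathcal T$. The same contraction estimate and (2.2) therefore give (b).

The map $\mathcal T$ preserves the symmetries. Finally, $(\partial_xn_\pm)n_\pm=\pm\frac i2F'\sigma_3$, which gives (2.5) for every $\Pi_n$ with $n\ge1$. ∎

## 3. The String Equation

### 3.1. Transport to positive time

Let $\Phi(P,\lambda)$ solve both Lax equations, with $\Phi=I$ at $P=0$. It is unitary for real $\lambda$. The terms of $U$ and $V$ containing derivatives of $u$ are anti-Hermitian. Hence, with no assumption on their size,
$$\|\Phi^{\pm1}\|\le e^{C\delta/\epsilon},\qquad P\in\mathscr D,\quad\tfrac14\le|\lambda|\le4. \tag{3.1}$$
We take $\delta$ so small that the exponentially small errors of §2 absorb the finitely many such factors that occur below.

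Write $\Pi^{00}=\Pi^0|_{x=0}$ and $\tilde\Pi=\Phi\Pi^{00}\Phi^{-1}$. We first remove the essential singularities of $\tilde\Pi$ at $0$ and $\infty$.

Define $K$ by $K_x=\frac12\Pi^0_x\Pi^0K$ and $K(0)=I$, so that $K(x)\Pi^{00}=\Pi^0(x)K(x)$. Put
$$T^\pm=\Phi(P)\Phi(x\pm t,0)^{-1},\qquad\Phi^\pm=T^\pm K(x\pm t)\exp\Big(\frac{\Pi^{00}}\epsilon\int_0^{x\pm t}p_\epsilon\,dx\Big). \tag{3.2}$$
By Proposition 2.2(a), $\Phi^\pm\approx\Phi$ for $\frac14\le|\lambda|\le4$.

The matrix $T^\pm$ is the transfer matrix of $V\mp U$ along a characteristic. So $T^+$ is holomorphic at $\infty$ and $T^-$ at $0$, with values $e^{\pm i(u(P)-F(x\pm t))\sigma_3/4}$. Consequently
$$\Pi^\pm:=\Phi^\pm\Pi^{00}(\Phi^\pm)^{-1}=T^\pm\Pi^0(x\pm t)(T^\pm)^{-1}$$
is holomorphic at $\infty$, respectively $0$, with the leading term in (2.5). Its next coefficient $\pi_\pm\sigma_3$ obeys $\epsilon(\partial_t\mp\partial_x)\pi_\pm=-\sin u$. The function $\epsilon(u_t\pm u_x)$ obeys the same equation, so (2.5) persists.

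Take $\Pi^+$ for $|\lambda|>3$ and $\Pi^-$ for $|\lambda|<3$, and remove the exponentially small jump by a Cauchy integral. The result $\Pi(P,\lambda)$ is holomorphic on $\mathscr O_{r/4}$ and satisfies (2.4). It satisfies (2.5) up to exponentially small errors, and $\Pi\approx\tilde\Pi$ for $\frac14\le|\lambda|\le4$.

Integrating along the segment from $0$ to $P$, define
$$\beta_\epsilon=\int_0^P\tfrac12\operatorname{tr}\big(\Pi\,(U_z\,dx+V_z\,dt)\big),\qquad 4i(U_z\,dx+V_z\,dt)=\lambda n_+\,d(x+t)+\lambda^{-1}n_-\,d(x-t). \tag{3.3}$$
With $\tilde\Pi$ in place of $\Pi$, the integrand is the differential of $\frac\epsilon2\operatorname{tr}(\tilde\Pi\Phi_z\Phi^{-1})$. Thus
$$\beta_\epsilon\approx\tfrac\epsilon2\operatorname{tr}(\tilde\Pi\Phi_z\Phi^{-1}),\qquad\tfrac14\le|\lambda|\le4. \tag{3.4}$$

Extend the solutions of §2.1 by $\psi_j(P,z)=\Phi(P,z)\psi_j(0,z)$. By (2.3), the matrix
$$A=\epsilon\,(\partial_z\Psi_k)\Psi_k^{-1}$$
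does not depend on $k$. It is traceless and holomorphic on the whole disc $|z|\le4r$.

**Proposition 3.1 (String equation).** *For $r/4\le|z|\le4r$,*
$$A\approx\big(\Theta'+\beta_\epsilon+O(\epsilon)\big)\Pi+\tfrac\epsilon2\Pi_z\Pi, \tag{3.5}$$
*where the scalar $O(\epsilon)$ does not depend on $P$.*

*Proof.* The matrix $\Psi_k\sigma_3\Psi_k^{-1}$ solves $\epsilon Y_z=[A,Y]$. By Proposition 2.2(b), $\epsilon\tilde\Pi_z-[A,\tilde\Pi]\approx0$ at $P=0$. This expression evolves by conjugation with $\Phi$, so it remains exponentially small.

Every traceless $A$ equals $\frac12\operatorname{tr}(A\tilde\Pi)\tilde\Pi+\frac12[A,\tilde\Pi]\tilde\Pi$. Also $A=\Phi A|_{P=0}\Phi^{-1}+\epsilon\Phi_z\Phi^{-1}$. So (2.2) and (3.4) evaluate the trace. ∎

### 3.2. A uniform bound

So far $\Pi$ could be exponentially large. The string equation rules this out.

**Proposition 3.2.** *If $\delta$ is small, then $\Pi$ is bounded on $\mathscr O_{r/2}$ and $A$ is bounded on $|z|\le3r$, uniformly in $P\in\mathscr D$ and $\epsilon$. With $\gamma_\epsilon=\Theta'+\beta_\epsilon$,*
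$$A=\gamma_\epsilon\Pi+O(\epsilon),\qquad\beta_\epsilon=O(|P|),\qquad r\le|z|\le2r. \tag{3.6}$$

*Proof.* Let $N(P)\ge1$ be the larger of $1$ and the maximum of $\|\Pi\|$ over $\mathscr O_{r/2}$ and the segment $[0,P]$.

On $|z|=r/4$ we have $\|\Pi\|\le Ce^{C\delta/\epsilon}$. The three-circles theorem then gives $\|\Pi\|\le CN$ for $|z|\ge r/2-\epsilon/\delta$. By Cauchy's estimate, $\epsilon\|\Pi_z\|\le C\delta N$ on $r/2\le|z|\le3r$. Also $|\beta_\epsilon|\le C\delta N$ there. So (3.5) gives
$$A=\Theta'\Pi+O(\delta N^2),\qquad r/2\le|z|\le3r .$$

The quotient $(\lambda+\lambda^{-1})^2/\Theta'$ is holomorphic in the disc. On this annulus, $Y=(\lambda+\lambda^{-1})^2\Pi$ is therefore within $O(\delta N^2)$ of a function holomorphic in the disc. By (2.4), the same holds around $\lambda=-i$.

The exterior Laurent parts of $Y$ on the two annuli are thus $O(\delta N^2)$ on $\mathscr O_{r/2}$. Subtracting them leaves a Laurent polynomial with powers $\lambda^{-2},\dots,\lambda^2$.

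For $\lambda\in[1,2]$, $\tilde\Pi$ is a Hermitian involution and has norm $1$. The coefficients of the Laurent polynomial are therefore $O(1+\delta N^2)$. It follows that
$$N\le C_0(1+\delta N^2),$$
where we may take $C_0\ge N(0)$. If $4C_0^2\delta<1$, the continuous function $N$ cannot reach $2C_0$.

The maximum principle now bounds $A$. Finally $\Pi_z$ is bounded on $r\le|z|\le2r$, so (3.5) gives (3.6). ∎

## 4. Solution of the Scalar Problem

For a $\mathbb T$-valued triple, put $\rho=\max_jh_j$. A point has *label* $j$ if $h_j<0$ there.

**Proposition 4.1.** *If $h$ and $\tilde h$ are continuous $\mathbb T$-valued triples of subharmonic functions, then $D=\max_j|h_j-\tilde h_j|$ is subharmonic. Problem 1.1 has at most one solution.*

*Proof.* Suppose $D(z_0)>0$. We may assume that $\rho\ge\tilde\rho$ at $z_0$ and that $z_0$ has label $j$ for $h$. Near $z_0$ we have $h_j=-h_{j+1}$, so $h_j$ is harmonic. The subharmonic function $\tilde h_j-h_j$ lies below $D$ and equals it at $z_0$. So $D$ has the sub-mean property.

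For two solutions, (1.4) gives $D=|f-\tilde f|$ on the annulus. These functions join to a bounded subharmonic function on $\mathscr S$ with zero boundary values, which must vanish. ∎

In particular, any solution satisfies $h_j(z^*)=h_{-j}(z)$.

Call an open set a *chart* for $q$ if a primitive $g$ of $\sqrt q$ maps it conformally onto a disc.

**Proposition 4.2.** *Problem 1.1 has a solution. If $\epsilon\to0$ and $P_\epsilon\to P$, then $\beta_\epsilon\to\beta$, $-\det A\to q$ and $\epsilon\log\|\psi_j\|\to h_j$, locally uniformly. The function $q$ has four zeros, which tend to $0$ as $P\to0$. On each chart there are $j\ne k$ such that*
$$h_j=-h_k=\operatorname{Re}g+\text{const}. \tag{4.1}$$

*Proof.* By uniqueness it suffices to work along subsequences. The functions $\epsilon\log\|\psi_j\|$ are subharmonic and bounded. They are uniformly Lipschitz in $z$ because $A$ is bounded. We may assume that they converge to $h_j$, that $\beta_\epsilon\to\beta$, and that $A\to A_\infty$.

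By (3.6), $q=-\det A_\infty$ equals $(\Theta'+\beta)^2$ on the annulus. Hence $q=\Theta'^2+O(|P|)$ on the disc, and Rouché's theorem gives the four zeros.

*Exterior condition.* By (2.4) and (3.3), $\beta$ is odd in $\lambda$, imaginary on $\partial\mathscr S$, and real for real $z$. By (2.5),
$$\beta=\tfrac12(x\cosh z+t\sinh z)+O(e^{-|\operatorname{Re}z|}). \tag{4.2}$$
The symmetry makes $\mu:=\frac1{2\pi i}\oint\beta\,dz$ real. So $f=\operatorname{Re}\int\beta\,dz$ is single-valued. Normalized by $f-f_0\to0$ as $\operatorname{Re}z\to+\infty$, it satisfies the exterior condition.

*Matching.* Along a path from the annulus to $\partial\mathscr S$, choose a unit eigenvector $e(z)$ of $\Pi^{00}$ with eigenvalue $\pm1$ and bounded derivative. Put $\phi=\Phi e$. Differentiating $\phi=\frac12(I\pm\tilde\Pi)\phi$ and using (3.4) gives
$$\epsilon\phi_z=\pm\beta_\epsilon\phi+O(\epsilon\|\phi\|).$$
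Since $\|\phi\|=1$ on $\partial\mathscr S$, we get $\epsilon\log\|\phi\|\to\pm f$. By Proposition 2.2(b), $\psi_k(0,z)$ is an eigenvector for $(-1)^{k+1}$ up to an exponentially small relative error. Its size is given by (2.2). This proves (1.4).

*Interior condition.* By (2.1), the largest $h_j$ is attained at least twice, and
$$d:=\min_{j\ne k}(h_j+h_k)\ge0 .$$
We must show $d=0$. By (1.4) this holds on the annulus.

Near a point where $q\ne0$, the WKB theorem gives solutions $\phi_\pm$ of $\epsilon\phi_z=A\phi$ with $\epsilon\log\|\phi_\pm\|\to\pm v$, where $v=\operatorname{Re}g$. Their directions tend to the two eigenlines of $A_\infty$. Expanding $\psi_j$ in this basis gives
$$h_j=\max(\alpha_j+v,\ \alpha_j'-v),\qquad\alpha_j,\alpha_j'\in[-\infty,\infty). \tag{4.3}$$
Since $\sum\psi_j=0$, each of $\max\alpha_j$ and $\max\alpha_j'$ is attained at least twice. Some index $l$ therefore attains both, and $h_l$ is the largest function on the whole neighborhood. There $d=h_j+h_k$ for the remaining fixed pair.

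So $d$ is subharmonic off the zeros of $q$, and by continuity everywhere. The maximum principle gives $d=0$. Locally $h_j=-h_k$ is then harmonic, so one term of (4.3) strictly dominates. This proves (4.1) locally. It extends over a chart because $\rho=|v+\text{const}|$ does, and the set $\rho>0$ has at most two components there. ∎

We record three consequences. The solution depends continuously on $P$. A chart carries at most two labels. Finally, $\rho=0$ at each simple zero of $q$, as one sees by continuing (4.1) around it.

Call a double zero $S$ of $q$ *removable* if $h_j+h_k=0$ near $S$ for some fixed $j\ne k$.

**Proposition 4.3.** *Let $q$ have a real double zero $S$ and two simple zeros.*

*(a) If $\rho(S)>0$, or if the simple zeros are real, then $S$ is removable.*

*(b) If $S$ is removable, every sufficiently close pair $(h,q)$ satisfying the interior condition and (4.1) has a removable double zero near $S$.*

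*(c) If $S$ is removable, every limit $A_\infty$ vanishes at $S$.*

*Proof.* (a) The case $\rho(S)>0$ is clear. Suppose the simple zeros are real. If $S$ is not between them, then $q>0$ between $S$ and the nearer one, so $\rho(S)>0$.

If $S$ is between them, then $q\le0$ and $\rho=0$ on the whole interval. The labels on its two sides differ and are exchanged by $j\mapsto-j$, so they are $1$ and $2$. Each of the four sectors at $S$ borders the interval. Hence $h_1+h_2=0$ near $S$.

(b) Take a small circle around $S$. For a nearby triple the third label does not occur on this circle. Near points with $\rho>0$ this follows from continuity. Near the other points a chart already carries both labels $j$ and $k$.

So the nonnegative subharmonic function $h_j+h_k$ of the nearby triple vanishes on the circle, hence inside it. There $h_j$ is harmonic and $q=(2\partial_zh_j)^2$, so the two zeros coincide.

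(c) On the circle one term of (4.3) dominates for $j$, and the other for $k$. Thus $(\psi_j,\psi_k)\sigma_3(\psi_j,\psi_k)^{-1}\to A_\infty/(2\partial_zh_j)$ uniformly there. The left side is holomorphic inside, so the right side is too. But $\partial_zh_j(S)=0$. ∎

We distinguish four configurations of zeros.

- **Type R:** a real double zero between two real simple zeros.
- **Type L:** a real double zero with $\rho>0$, and two nonreal simple zeros.
- **Simple:** four simple zeros.
- **Exceptional:** a triple zero, or a real double zero with $\rho=0$ together with two nonreal zeros.

The first three are open conditions, by Proposition 4.3 in the case of types R and L.

## 5. The Scalar Problem near the Crossing

### 5.1. Limit profiles

Let $t>0$ and $\ell=\max|z_j|$. Then $\gamma$ and $f$ continue to $|z|>\ell$. By (4.1), $\rho=|f+\operatorname{Re}\Theta|$ for $\ell<|z|<2r$. By (4.2), oddness in $\lambda$ and Cauchy's formula,
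$$\beta(z)=\tfrac12(x\cosh z+t\sinh z)+\frac1{2\pi i}\oint\frac{\gamma(z')\,dz'}{\sinh(z-z')}, \tag{5.1}$$
where the contour encloses the zeros but not $z$. If $\ell$ were $0$, then $\gamma$ would be holomorphic with a double zero at $0$, and (5.1) would force $x=t=0$. So $\ell>0$.

**Proposition 5.1.** *Let $P_n\to0$ with $t_n>0$. Along a subsequence, $h_j(\ell\zeta)/(\kappa\ell^3)$ converges locally uniformly on $\mathbb C$, and*
$$\frac{q(\ell\zeta)}{\kappa^2\ell^4}\to Q(\zeta)=9\zeta^4+6y\zeta^2+6m\zeta+e_0,\qquad y=\lim\frac x{2\kappa\ell^2},\quad m=\lim\frac\mu{\kappa\ell^3}\ge0 .$$
*Here $(y,m)\ne(0,0)$, and this pair determines the limit. If $m>0$, then*
$$\mu\sim\frac{3t}{2\log(1/t)},\qquad\frac x{\sigma(t)}\to\frac y{m^{2/3}}.$$
*If $m=0$, then $x/\sigma(t)\to\pm\infty$ according to the sign of $y$. The limit is then of type R for $y<0$ and of type L for $y>0$.*

*Proof.* First, $\rho$ vanishes at some zero of $q$. Its zero set enters the disc along six arcs, near the rays $\operatorname{Re}z^3=0$. An arc meeting no zero of $q$ keeps its pair of labels, so it must leave by the opposite ray. Three disjoint arcs cannot do this. Since $|\nabla\rho|=|q|^{1/2}$, it follows that $\rho=O(\ell^3)$ for $|z|\le3\ell$.

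Take the contour $|z'|=2\ell$ in (5.1), on which $\gamma=O(\ell^2)$. Then $\mu=O(\ell^3)$. For $3\ell\le|z|\le2r$,
$$\beta=\tfrac12(x\cosh z+t\sinh z)+\frac\mu{\sinh z}+O\Big(\frac{\ell^4}{|z|^2}\Big),\qquad f=f_0+\mu\log\Big|\tanh\frac z2\Big|+O\Big(\frac{\ell^4}{|z|}\Big).$$
Averaging $\gamma$ and $f+\operatorname{Re}\Theta$ over $|z|=3\ell$ gives
$$x=O(\ell^2),\qquad\tfrac12t=\mu\log(1/\ell)+O(\ell^3). \tag{5.2}$$

These bounds give compactness and $m\ge0$. They also give $\sqrt Q=3\zeta^2+y+m/\zeta+O(\zeta^{-2})$, which yields the form of $Q$. The limit inherits (4.1), so parts (a) and (b) of Proposition 4.3 apply to it.

For $3\ell\le|z|\le2r$ we now have $\nabla f=O(\ell^2)$ and $f=O(\ell^2|z|)$. Hence (1.4) persists for $|z|\ge C\ell$. In the limit it holds for large $\zeta$, with $f+\operatorname{Re}\Theta$ replaced by $\operatorname{Re}(\zeta^3+y\zeta+m\log\zeta)+O(1)$.

For two such triples with the same $(y,m)$, the function $D$ of Proposition 4.1 is bounded on $\mathbb C$, hence constant. Their polynomials $Q$ therefore agree. If $Q$ has a simple zero, both triples vanish there, so $D=0$.

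For $m=0$ one such triple is $h_j=-\frac32\operatorname{Re}S_j(\xi)$, with $\xi=\zeta^2+\frac23y$ and $S_j$ as in §2.1. So $Q=9\zeta^2(\zeta^2+\frac23y)$. This excludes $y=0$, since $Q$ has a zero of modulus one, and it gives the stated types. For $m>0$, $Q$ is not a square, so it has a simple zero.

Finally, (5.2) says that $t/(2\kappa\ell^3\log(1/\ell))\to m$. If $m>0$, then $\log(1/t)\sim3\log(1/\ell)$. This gives the formula for $\mu$, and $\sigma(t)\sim2\kappa^{1/3}\mu^{2/3}$. If $m=0$, then $t/\log(1/t)=o(\ell^3)$, while $|x|\asymp\ell^2$. ∎

We call these limits *profiles*. They form a compact set, so by uniqueness they depend continuously on $(y,m)$. If $m>0$ we rescale to $m=1$. Every real $y$ then occurs, as one sees by taking $x=y\sigma(t)$.

**Proposition 5.2.** *The profile with $m=1$ is of type R for $y<y_-$, simple for $y_-<y<y_+$, and of type L for $y>y_+$. It is exceptional at $y_\pm$.*

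*Proof.* Since $Q$ is not a square, any multiple zero $S$ is real. Comparing coefficients gives
$$Q=9(\zeta-S)^2W^2,\qquad W^2=(\zeta+S)^2-\frac1{3S},\qquad y=-3S^2-\frac1{2S}. \tag{5.3}$$

For $S>0$ the other two zeros are real and $y\le y_-$. Equality holds exactly at $S=12^{-1/3}$, where the zero is triple.

For $S<0$ the other zeros are nonreal, and $S\mapsto y$ is an increasing bijection onto $\mathbb R$. A primitive of $\sqrt Q$ is
$$W^3-3S(\zeta+S)W+\operatorname{arcsinh}\big(\sqrt{-3S}\,(\zeta+S)\big).$$
Its real part vanishes at the simple zeros. At $S$ it equals $I(\theta)$, where $\sinh^2\theta=12|S|^3$. So $\rho(S)=|I(\theta)|$.

Exceptional profiles can therefore occur only at $y_\pm$. On each of the three complementary intervals, the set where $Q$ has a multiple zero is closed. It is also open, by Proposition 4.3.

As $y\to\mp\infty$, the normalized profiles tend to those with $m=0$. Hence they are of type R for all $y<y_-$ and of type L for all $y>y_+$. By continuity they are exceptional at $y_\pm$, with a triple zero at $y_-$.

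If $Q$ had a multiple zero throughout $(y_-,y_+)$, then $S<0$ there. By continuity $Q$ would have nonreal zeros at $y_-$, which is false. ∎

### 5.2. Uniqueness of the caustics

**Proposition 5.3.** *For small $t>0$, there is at most one exceptional point $(x,t)$ with $x/\sigma(t)$ near $y_-$, and at most one with $x/\sigma(t)$ near $y_+$.*

*Proof.* Otherwise there are $t_n\to0$ and $x_n\ne x_n'$, both exceptional, whose rescaled solutions tend to the same exceptional profile. Let $\Delta$ denote the difference between the two solutions, and put $N=\max_{|z|=2\ell}|\Delta\gamma|$.

By (5.1) we have $N>0$, $\Delta x=O(N)$, and $\Delta\gamma=O(N)$ for $3\ell\le|z|\le2r$. Along a subsequence, $\Delta q(\ell\zeta)/(N\ell^2)$ therefore tends to a nonzero polynomial $Q_1$ of degree at most two.

At a point of $|z|=3\ell$, integrating (5.1) gives $\Delta f=\Delta\mu\log\ell+O(N\ell)$, because $\Delta t=0$. On the other hand, $f+\operatorname{Re}\Theta$ is the real part of the integral of $\gamma$ from a simple zero. Choosing a zero that stays simple in the limit gives $\Delta f=O(N\ell)$.

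Hence $\Delta\mu=o(N\ell)$. This means that $Q_1/\sqrt Q$ has no residue at infinity, so $Q_1$ has no linear term.

If both solutions have triple zeros, then $Q_1$ vanishes to second order at $S\ne0$. This forces $Q_1=0$, a contradiction.

If both have double zeros, then $Q_1(S)=0$, so $Q_1=c(\zeta^2-S^2)$. For both solutions, $\operatorname{Re}\int\sqrt q\,dz$ vanishes between a simple zero and the double zero. The integrand vanishes at both endpoints, so this condition linearizes to $\operatorname{Re}\int Q_1/\sqrt Q=0$. In the scaling of (5.3) the integral is $\pm\frac c3W(S)$, and $W(S)^2=4S^2-1/(3S)>0$. Again $Q_1=0$. ∎

## 6. The Outer Model Problem and Its Solution

Suppose the zeros of $q$ are simple, and work in the disc $|z|\le3r/2$. By (4.1), the set $\rho=0$ is a graph with four trivalent vertices and six ends. It has no cycle, by the maximum principle, and counting vertices and ends shows that it is connected.

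This tree divides the disc into faces $\Omega_0,\dots,\Omega_5$, where $\Omega_k$ meets the circle around $\arg z=k\pi/3$. The faces $\Omega_k$ and $\Omega_{k+3}$ have the same label and cannot be adjacent. So the three interior edges meet at one vertex, and they separate either the even or the odd faces. By symmetry, the central vertex and exactly one other are real.

Join the two ends near $\arg z=\pm\pi/2$ to $\partial\mathscr S$ by vertical cuts. On each half of the exterior region, let $\mathfrak g$ be the primitive of $\beta$ for which $\mathfrak g-\frac12(x\sinh z+t\cosh z)$ tends to $0$ at infinity. Then $\operatorname{Re}\mathfrak g=f$. Since $\vartheta_1=\pi\mu$, we have $\mathfrak g_{\rm right}-\mathfrak g_{\rm left}=\pm i\vartheta_1$ on the upper and lower cuts.

Let $g_k$ be the continuation of $(-1)^k(\Theta+\mathfrak g)$ into $\Omega_k$, so that $\operatorname{Re}g_k=\rho>0$. On the edge between $\Omega_k$ and $\Omega_l$, the sum $g_k+g_l=i\vartheta_{kl}$ is constant.

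Four of the outer constants vanish and the other two are $\mp\vartheta_1$. Since $g_0$ and $g_3$ are real on the real axis, the interior constants are $0$ and $\pm\vartheta_2$. Put $\hat U=(U/p)|_{P=0}$.

**Riemann-Hilbert Problem 6.1 (Outer model problem).** Find a $2\times2$ matrix $\dot M$ of determinant one on the closed upper half $\lambda$-plane with the following properties.

- **Analyticity:** $\dot M$ is holomorphic off the tree, the circle and the cuts, including at $\lambda=0$ and $\lambda=\infty$. It has continuous boundary values, except that $\dot M=O(|z-z_j|^{-1/4})$ at the zeros of $q$.
- **Jump conditions:**
  - On the edge between $\Omega_k$ and $\Omega_l$, where $l\equiv k+1\pmod3$, we have $\dot M|_{\Omega_l}=\dot M|_{\Omega_k}Je^{-i\vartheta_{kl}\sigma_3/\epsilon}$.
  - On the arc of the circle bounding $\Omega_k$, we have $\dot M_{\rm in}=\dot M_{\rm out}E_k$, with $E_k$ continued analytically.
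  - On the upper and lower cuts, we have $\dot M_{\rm left}=\dot M_{\rm right}e^{\pm i\vartheta_1\hat U/\epsilon}$.
- **Normalization:** $\dot M$ is unitary for real $\lambda$, and $\dot M=I$ at $\lambda=\infty$.

**Proposition 6.1.** *This problem has a unique solution for all values of the two angles. Away from the $z_j$ it is bounded uniformly in the angles, and locally uniformly in $P$.*

*Proof.* The jumps are consistent where the circle meets the tree, because $E_{k+1}=E_kJ$ and $E_k\sigma_3E_k^{-1}=(-1)^k\hat U$. Around a vertex their product is off-diagonal with determinant one. Its eigenvalues are $\pm i$, so there is a local solution built from $(z-z_j)^{\sigma_3/4}$.

The jump conditions thus define a holomorphic $SL_2$-bundle on a disc containing the closed half-plane. Such a bundle is trivial, so they have a solution $M_0$.

For real $\lambda$ the jumps on the cuts are unitary. Hence $M_0M_0^\dagger$ is real-analytic and positive definite on the circle $\mathbb R\cup\{\infty\}$. By the Wiener–Masani theorem [18], it equals $BB^\dagger$ with $B^{\pm1}$ holomorphic on the closed half-plane. A constant unitary multiple of $B^{-1}M_0$ is the required solution.

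The ratio of two solutions extends to the sphere by reflection, so it is $I$. The solution depends continuously on the parameters, and the angles range over a compact torus. This gives the bounds. ∎

## 7. Proofs of Theorems

### 7.1. Proof of Theorem 1.1 (Uniform finite-gap approximation)

On the matrices (1.3), the two Lax equations define vector fields in the variables $(\dot u,\dot u_T,\dot u_X,L_0)$. The coefficients of $\lambda^{\pm2}$ identify $\dot u_T$ and $\dot u_X$ with the derivatives of $\dot u$. Those of $\lambda^{\pm1}$ give $(\partial_T\mp\partial_X)(\dot u_T\pm\dot u_X)=-\sin\dot u$.

So the zero-curvature equation holds and the fields commute. They are complete because $L^2$ is conserved and $L$ is Hermitian for real $\lambda$. Every matrix (1.3) therefore generates a solution of genus at most two.

By (3.6), $\gamma_\epsilon/(4\sinh^2z)$ has a bounded logarithm on $r\le|z|\le2r$, real for real $z$. As a function of $w=\lambda^2$, split it into $\varphi_{\rm in}$, holomorphic inside the annulus, and $\varphi_{\rm out}$, holomorphic outside it and zero at $w=\infty$. Put
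$$\mathfrak r=(\lambda+\lambda^{-1})^2e^{\varphi_{\rm out}(\lambda^2)}=-\gamma_\epsilon e^{-\varphi_{\rm in}} .$$
On the annulus, $\mathfrak r\Pi=-e^{-\varphi_{\rm in}}A+O(\epsilon)$. Subtracting exterior Laurent parts as in Proposition 3.2 gives a Laurent polynomial $L_\epsilon(P)$ with
$$L_\epsilon=\mathfrak r\Pi+O(\epsilon)\ \text{ on }\mathscr O_r,\qquad L_\epsilon=-e^{-\varphi_{\rm in}}A+O(\epsilon)\ \text{ for }|z|\le2r. \tag{7.1}$$

By (2.4) and (2.5), after an exponentially small change $L_\epsilon$ has the form (1.3). Its entries are the true values of $u,\epsilon u_t,\epsilon u_x$ at $P$, and $b=e^{\varphi_{\rm out}(0)}$. Its coefficients and $1/b$ are uniformly bounded.

Let $P'=P+\epsilon(X,T)$, reducing $\delta$ so that the estimates apply at $P'$. By (3.3) and (3.4), $\mathfrak r(P')=\mathfrak r(P)+O(\epsilon)$ for $\lambda\in[1,2]$. On this interval,
$$L_\epsilon(P')=\mathfrak r(P)\tilde\Pi(P')+O(\epsilon),$$
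and the first term on the right solves both Lax equations exactly. So the coefficients of $L_\epsilon(P')$ solve the integrated equations of the two flows up to $O(\epsilon)$. Gronwall's inequality proves the theorem, with $\dot u$ generated by $L_\epsilon(P)$. ∎

### 7.2. Proof of Theorem 1.2 (The limiting spectral curve)

Existence, uniqueness and the count of zeros are in Propositions 4.1 and 4.2. By (7.1), any limit of $-\det L_\epsilon$ is a nonvanishing multiple of $q$ in the disc. Its monic quartic therefore has the roots $-e^{2z_j}$. The convergence is uniform because $P$ was allowed to vary with $\epsilon$.

Expand (3.3) using (2.5) and $\Pi^2\approx I$. Up to exponentially small errors, the two relevant coefficients of $4i\beta_\epsilon$ are primitives of the closed forms
$$-\tfrac12\epsilon^2(u_t+u_x)^2\,d(x+t)+\cos u\,d(x-t),\qquad-\cos u\,d(x+t)+\tfrac12\epsilon^2(u_t-u_x)^2\,d(x-t).$$
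These forms are bounded, and their primitives converge uniformly to $b_+$ and $b_-$. The weak limits follow. ∎

### 7.3. Proof of Theorem 1.3 (The two-phase region)

Fix a small $\eta>0$. Let $P$ be close to $0$, with $t>0$ and $|x/\sigma(t)-y_\pm|\ge\eta$. Then $P$ has the type that Proposition 5.2 assigns to $y=x/\sigma(t)$. Otherwise a sequence of counterexamples would converge to a profile, contradicting the openness of the three types.

In the two remaining windows, the rescaled $q$ is close to an exceptional profile. Any multiple zero there is either exceptional or, by Proposition 4.3(a), removable. On an $x$-interval without exceptional points, having a multiple zero is thus an open and closed condition.

Since the type changes across each window, each window contains an exceptional point. By Proposition 5.3 it contains exactly one, which we call $x_\pm(t)$. These functions are continuous because their graphs are closed. Their asymptotics follow because $\eta$ is arbitrary. The type is R to the left of $x_-$, simple between $x_-$ and $x_+$, and L to the right of $x_+$.

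It remains to identify the local limits for types R and L. By Proposition 4.3(c) and (7.1), the limiting $L$ vanishes at $\lambda^2=-e^{2S}$, and the flows preserve this. Hence
$$L=(\lambda+e^{2S}\lambda^{-1})(\lambda n_++c\,\sigma_3-b'\lambda^{-1}n_-),\qquad c=\dot u_T+\dot u_X=b'(\dot u_T-\dot u_X),$$
where $b'=be^{-2S}>0$. So $\dot u$ is constant in a spacelike direction and is a superluminal traveling wave.

The square of the second factor is $\lambda^2+b'^2\lambda^{-2}+2b'(\mathcal E-1)$, where $\mathcal E=\frac12(\dot u_T^2-\dot u_X^2)+1-\cos\dot u$ is the pendulum energy. Its roots in $\lambda^2$ are negative and distinct exactly when $\mathcal E>2$, and nonreal exactly when $0<\mathcal E<2$. So type R is rotational and type L is librational. ∎

### 7.4. Proof of Theorem 1.4 (Pointwise two-phase asymptotics)

The count of real zeros was proved in §6. Define
$$M=\Psi_k(P,z)e^{-g_k\sigma_3/\epsilon}\ \text{ in }\Omega_k,\qquad M=\Phi\,e^{-\mathfrak g\Pi^{00}/\epsilon}\ \text{ outside the circle},$$
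with $\Phi$ replaced by $\Phi^+$ for $|\lambda|>3$ and by $\Phi^-$ for $|\lambda|<\frac13$. This matrix is unitary for real $\lambda$.

The exponents in (3.2) and in $M$ cancel at $\infty$ and $0$. So $M$ is holomorphic there, and the values of $T^\pm$ and $K$ give
$$M|_{\lambda=\infty}=e^{i(u-F(0))\sigma_3/4},\qquad M|_{\lambda=0}=e^{-i(u-F(0))\sigma_3/4}. \tag{7.2}$$

By (2.3), the jump from $\Omega_k$ to $\Omega_l$, where $l\equiv k+1\pmod3$, is
$$\begin{pmatrix}1&0\\e^{-2g_k/\epsilon}&1\end{pmatrix}Je^{-i\vartheta_{kl}\sigma_3/\epsilon}.$$
Absorb the triangular factor into a lens in $\Omega_k$ along that edge. For an outer edge, let the lens boundary meet the circle at $\arg z=k\pi/3$. The jumps are now as follows.

- On the tree they equal those of $\dot M$.
- On the lens boundaries they are exponentially close to $I$ away from the vertices, because $\operatorname{Re}g_k>0$.
- On the circle and the cuts they equal those of $\dot M$ up to $O(\epsilon)$. This uses (2.2), Proposition 2.2 and $\mathfrak g=O(\delta)$.
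- On $|\lambda|=3$ and $|\lambda|=\frac13$ they are exponentially close to $I$.

Near a vertex $z_j$, the matrix $M$ is built from three holomorphic vectors obeying (2.1). The functions $g_k-g_k(z_j)$ are branches of the $3/2$ power of a local coordinate, and the constants $g_k(z_j)$ are imaginary. The three subdominant Airy solutions, suitably normalized, also obey (2.1). The standard Airy parametrix [6] therefore has exactly the jumps of $M$ in a fixed disc around $z_j$, and matches $\dot M$ to $I+O(\epsilon)$ on its boundary.

Let $\mathcal R$ be $M$ times the inverse of the Airy parametrix in these four discs, and $M\dot M^{-1}$ elsewhere. Extend it to the sphere by $\mathcal R(\lambda^*)^\dagger\mathcal R(\lambda)=I$. It has no jump on the real axis. By Proposition 6.1, all its jumps are $I+O(\epsilon)$, on a contour that is independent of $\epsilon$ and avoids $0$ and $\infty$.

Small-norm theory [6] gives $\mathcal R(\infty)^{-1}\mathcal R(0)=I+O(\epsilon)$. Together with (7.2), this yields
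$$e^{-i(u-F(0))\sigma_3/2}=\dot M|_{\lambda=0}+O(\epsilon),$$
locally uniformly in $P$. ∎
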